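# Minimum $k$-partition of a submodular function in polynomial time for every fixed $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a submodular function $f$ on an $n$-element set $V$, the minimum $k$-partition problem asks for a partition of $V$ into $k$ nonempty parts minimizing $f(V_1)+\dots+f(V_k)$. It generalizes minimum $k$-cut in graphs and hypergraphs. Polynomial-time algorithms were known for $k\le5$, and it was a long-standing open question whether one exists for every fixed $k$. We give such an algorithm. It is deterministic, uses only a value oracle, and runs in $n^{O(k^3)}$ time. We also prove that a strictly submodular function has at most $\binom{n-1}{k-1}^2$ minimum $k$-partitions.

## 1. Introduction

A function $f:2^V\to\mathbb R$ is *submodular* if $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y\subseteq V$. It is *strictly submodular* if the inequality is strict whenever neither set contains the other. A *$k$-partition* is a partition of $V$ into $k$ nonempty parts. The *cost* of a partition $\mathcal P$ is $f(\mathcal P)=\sum_{P\in\mathcal P}f(P)$. We seek a $k$-partition of minimum cost. We write $n=|V|$, and evaluations of $f$, arithmetic operations and comparisons take unit time.

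### Previous work

For the cut function of a graph, this is the minimum $k$-cut problem. Goldschmidt and Hochbaum [7] showed that it is NP-hard when $k$ is part of the input and polynomial for fixed $k$. Later algorithms use random contraction [13] or tree packing [20]. These methods also bound the number of near-minimum $k$-cuts [8], and Cong and Xu [5] recently determined the sharp exponent. Hypergraph $k$-cut, another special case, was solved for fixed $k$ by Chandrasekaran, Xu and Yu [3] with randomization, and by Chandrasekaran and Chekuri [1] deterministically.

The question behind this line of work is whether submodularity alone makes the problem tractable for fixed $k$. The general problem was formulated by Zhao, Nagamochi and Ibaraki [21], and the question is raised, for example, in [1, 4, 18]. The best previous results were as follows.

| Case solved in polynomial time | Reference |
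|---|---|
| $k=2$ | Queyranne [17] |
| $k=3$ | Okumoto, Fukunaga and Nagamochi [16] |
| $k=4$ | Hirayama, Liu, Makino, Shi and Xu [10] |
| $k=5$ | Liu, Shi and Xu [15], November 2026 |
| $k\le6$, $f$ symmetric | [15], with a reduction of Chandrasekaran and Chekuri [2] |

In 1999 Queyranne announced an algorithm for symmetric $f$ and every fixed $k$, but the claim was retracted (see [1]). A preprint [9] announces an algorithm for monotone $f$. The later literature treats that case as open [18], and we do not use [9].

### Results

**Theorem 1.** *There is a deterministic algorithm that, given a value oracle for a submodular function $f:2^V\to\mathbb R$ and an integer $2\le k\le n$, finds a minimum $k$-partition in $n^{O(k^3)}$ time.*

No symmetry, monotonicity or nonnegativity is assumed. In particular, the following problems are polynomial for every fixed $k$:

* hypergraph $k$-partition, where the objective is the sum of the cut values of the parts;
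* hypergraph partitioning where a hyperedge that meets $h$ parts pays $h-1$ times its weight;
* partitioning a matroid into $k$ nonempty sets of minimum total rank.

By contrast, if one element of each part is prescribed, the problem is NP-hard already for graphs and $k=3$ [6].

Theorem 1 follows from a structural result.

**Theorem 2.** *For $2\le k\le n$, one can compute in $n^{O(k^2)}$ time a family $\mathcal C$ of $n^{O(k^2)}$ subsets of $V$ such that some member of $\mathcal C$ is the union of at least one and at most $k-1$ parts of a minimum $k$-partition.*

A general submodular function can have exponentially many minimum $k$-partitions, as $f=0$ shows. Strict submodularity restores a polynomial bound like the one for graphs.

**Theorem 3.** *For $2\le k\le n$, a strictly submodular function has at most $\binom{n-1}{k-1}^2$ minimum $k$-partitions. They can all be listed in $n^{O(k^3)}$ time.*

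The exponent in Theorem 1 must grow at least linearly with $k$; see Section 6.

### The idea

The algorithms of [1, 7] guess a few terminals and recover one optimal part as a minimum terminal cut. The structure theorem behind this approach fails for general submodular functions [1]. We instead test elements one at a time.

For each optimal part $V_j$, we define a *gap* that measures how far $V_j$ is from being a minimum cut for few terminals. Let $V_1$ have the largest gap $\Delta$. Every other part $V_j$ contains a *seed* of $O(k)$ elements such that adding any one element of $V_j$ to the seed raises the minimum cut by at most $\Delta/(8k)$. This gives a computable superset $U_j$ of $V_j$. We trim it using $O(k^2)$ guessed elements of $V_1$.

If some union of the sets $U_j$ is a proper union of optimal parts, we recurse on it and on its complement, as in the divide-and-conquer algorithms of [1, 12]. Otherwise, the elements wrongly included in the $U_j$ supply many almost free moves between parts. We combine these moves into two partitions and uncross them. The uncrossing gains $\Delta$, which is more than the moves cost, and this contradicts optimality.

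## 2. Preliminaries

Subtracting a constant from $f$ changes the costs of all $k$-partitions equally, so assume $f(\emptyset)=0$. For disjoint sets $A,B$, put
$$I(A,B)=f(A)+f(B)-f(A\cup B).$$
Splitting a part $A\cup B$ into $A$ and $B$ raises the cost of a partition by $I(A,B)$. Merging $A$ and $B$ lowers it by the same amount. Submodularity, applied to one argument at a time, gives
$$I(A,B)\le I(A',B')\qquad\text{if }A\subseteq A',\ B\subseteq B',\ A'\cap B'=\emptyset. \tag{1}$$

Define
$$g(X)=I(X,V\setminus X)=f(X)+f(V\setminus X)-f(V).$$
This function is symmetric and submodular. Applying submodularity to $X$ and $V\setminus Y$ gives
$$g(X\setminus Y)+g(Y\setminus X)\le g(X)+g(Y). \tag{2}$$

For disjoint $S,T$, the minimizers of $g$ over $\{X:S\subseteq X\subseteq V\setminus T\}$ are closed under union and intersection. So there is a unique smallest and a unique largest minimizer. Both can be found in polynomial time, because submodular functions can be minimized in strongly polynomial time [11, 19]. This is the only external result needed for Theorems 1 and 2.

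Let $Z$ be a part of a partition $\mathcal Q$, and let $X\subseteq V$ contain no other part of $\mathcal Q$. *Moving $X$ into $Z$* replaces $Z$ by $Z\cup X$ and every other part $Q$ by $Q\setminus X$. The number of parts does not change.

**Lemma 4.** *Moving $X$ into $Z$ raises the cost by at most $g(X)-g(X\cap Z)$.*

*Proof.* First, $f(Z\cup X)-f(Z)\le f(X)-f(X\cap Z)$. Let $Q_1,\dots,Q_m$ be the other parts, and put $W_i=(V\setminus X)\cup Q_1\cup\dots\cup Q_i$. Since $Q_i\cap W_{i-1}=Q_i\setminus X$, submodularity gives
$$f(Q_i\setminus X)-f(Q_i)\le f(W_{i-1})-f(W_i).$$
Add all these inequalities, using $W_0=V\setminus X$ and $W_m=V\setminus(X\cap Z)$. ∎

## 3. The algorithm

A *seed system* is a tuple $(S_1,\dots,S_k)$ of pairwise disjoint nonempty subsets of $V$, each of size at most $10k$. The following definitions are relative to a seed system.

* A set $X$ is *$j$-admissible* if $S_j\subseteq X$ and $X\cap S_i=\emptyset$ for all $i\ne j$.
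* For $v\notin\bigcup_{i\ne j}S_i$, the *cell* $X_j(v)$ is the smallest minimizer of $g$ among the $j$-admissible sets that contain $v$.
* For $\tau\in\mathbb R$ and $F\subseteq V$, let $U_j(\tau,F)$ be the largest set $U$ that is disjoint from $F\cup\bigcup_{i\ne j}S_i$ and satisfies
$$X_j(v)\subseteq U\quad\text{and}\quad g(X_j(v))\le\tau\qquad\text{for all }v\in U. \tag{3}$$

The sets $U$ with these properties are closed under union, so a largest one exists. To compute it, start from $V\setminus(F\cup\bigcup_{i\ne j}S_i)$ and repeatedly delete an element that violates (3). Enlarging $F$ can only shrink $U_j(\tau,F)$.

**The family $\mathcal C$** consists of the following sets.

* **Type (a).** For all disjoint $S,T\subseteq V$ with $1\le|S|\le2k-2$ and $|T|=k-1$, the largest minimizer of $g$ over $\{X:S\subseteq X\subseteq V\setminus T\}$.
* **Type (b).** For every seed system, every $F\subseteq V$ with $|F|\le2(k-1)^2$, every nonempty $J\subseteq\{2,\dots,k\}$ and all thresholds $(\tau_j)_{j\in J}$, the set $\bigcup_{j\in J}U_j(\tau_j,F)$.

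There are $n^{O(k^2)}$ choices of a seed system, $F$ and $J$. The threshold $\tau_j$ matters only through comparisons with the at most $n$ numbers $g(X_j(v))$, so $n+1$ choices for each $j$ suffice. Hence $\mathcal C$ has $n^{O(k^2)}$ members and can be computed in $n^{O(k^2)}$ time. Section 4 shows that it has the property stated in Theorem 2.

*Proof of Theorem 1, assuming Theorem 2.* We use recursion, returning $\{V\}$ when $k=1$. For $k\ge2$, compute $\mathcal C$. Consider every $U\in\mathcal C$ and every $1\le a\le k-1$ with $a\le|U|$ and $k-a\le|V\setminus U|$. Recursively find a minimum $a$-partition of $U$ and a minimum $(k-a)$-partition of $V\setminus U$ for the restrictions of $f$, which are submodular. Together they form a $k$-partition of $V$. Return the cheapest one found.

By Theorem 2, some pair $(U,a)$ yields an optimal partition. The recursion has depth less than $k$. Each call does $n^{O(k^2)}$ work and makes $n^{O(k^2)}$ further calls, so the total time is $n^{O(k^3)}$. ∎

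## 4. Proof of Theorem 2

Fix a minimum $k$-partition $\mathcal P=\{V_1,\dots,V_k\}$ of cost $\mathrm{OPT}$, and fix $t_i\in V_i$ for each $i$.

If $X$ contains no $t_i$ with $i\ne j$, then moving $X$ into $V_j$ gives a $k$-partition. Lemma 4 and the optimality of $\mathcal P$ therefore imply
$$g(X\cap V_j)\le g(X)\qquad\text{if }t_i\notin X\text{ for all }i\ne j. \tag{4}$$
This is the submodular form of the isolating-cut argument of [1, 6, 7].

For nonempty $S\subseteq V_j$, let
$$\kappa_j(S)=\min\{g(X):S\subseteq X\subseteq V_j\}.$$
This is nondecreasing in $S$ and at most $g(V_j)$. The *gap* of $V_j$ is
$$\Delta_j=g(V_j)-\max\{\kappa_j(S):S\subseteq V_j,\ 1\le|S|\le2k-2\}\ \ge0 .$$
Number the parts so that $\Delta:=\Delta_1$ is the largest gap.

Suppose first that $\Delta=0$. Choose $S\subseteq V_1$ with $1\le|S|\le2k-2$ and $\kappa_1(S)=g(V_1)$, and let $T=\{t_2,\dots,t_k\}$. By (4), $V_1$ minimizes $g$ over $\{X:S\subseteq X\subseteq V\setminus T\}$. So the largest minimizer $X$ contains $V_1$ and has $g(X)=g(V_1)$. By Lemma 4, moving $X$ into $V_1$ gives a minimum $k$-partition. One of its parts is $X$, a set of type (a), as required.

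From now on assume $\Delta>0$, and put
$$\varepsilon=\frac{\Delta}{8k}.$$
We show that some set of type (b) is a nonempty union of parts of $\mathcal P$ other than $V_1$.

### 4.1 Seeds

Let $S_1=\{t_1\}$. For $j\ge2$, start with a set attaining the maximum in the definition of $\Delta_j$, add $t_j$, and call the result $S_j$. Then $\kappa_j(S_j)\ge g(V_j)-\Delta$. While some $v\in V_j$ has $\kappa_j(S_j\cup\{v\})>\kappa_j(S_j)+\varepsilon$, add $v$ to $S_j$.

Since $\kappa_j\le g(V_j)$, this loop adds fewer than $8k$ elements. So $(S_1,\dots,S_k)$ is a seed system, which we fix from now on. For $j\ge2$ it satisfies
$$\kappa_j(S_j\cup\{v\})\le\kappa_j(S_j)+\varepsilon\qquad\text{for all }v\in V_j. \tag{5}$$

For $j\ge2$, define the *excess* of a $j$-admissible set $X$ as
$$e(X)=g(X)-\kappa_j(S_j).$$
A set is admissible for at most one index, so this notation is unambiguous. The excess has four properties.

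* **(E1)** $e(X)\ge0$. Indeed, (4) gives $g(X)\ge g(X\cap V_j)\ge\kappa_j(S_j)$.
* **(E2)** If $X$ and $X'$ are $j$-admissible, then so is $X\cup X'$, and $e(X\cup X')\le e(X)+e(X')$. This follows from submodularity and (E1) for $X\cap X'$.
* **(E3)** Let $X$ be $j$-admissible and $X'$ be $j'$-admissible, where $j,j'\ge2$ are distinct. Then $X\setminus X'$ is $j$-admissible and $X'\setminus X$ is $j'$-admissible. By (2), $e(X\setminus X')+e(X'\setminus X)\le e(X)+e(X')$.
* **(E4)** In any partition, moving a $j$-admissible set $X$ into a part $Z\supseteq S_j$ raises the cost by at most $e(X)$. This follows from Lemma 4 and (E1) for $X\cap Z$.

For $j\ge2$, abbreviate $U_j(F)=U_j(\kappa_j(S_j)+\varepsilon,\,F)$. Thus for every $v\in U_j(F)$, the cell $X_j(v)$ lies in $U_j(F)$ and has excess at most $\varepsilon$.

**Lemma 5.** *If $j\ge2$ and $F\subseteq V_1$, then $V_j\subseteq U_j(F)$.*

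*Proof.* Let $v\in V_j$. The set $X_j(v)\cap V_j$ is $j$-admissible and contains $v$. By (4) and the minimality of the cell, $X_j(v)\subseteq V_j$. Hence $g(X_j(v))=\kappa_j(S_j\cup\{v\})$, which is at most $\kappa_j(S_j)+\varepsilon$ by (5). So $V_j$ satisfies (3). It is also disjoint from $F$ and from the other seeds. ∎

### 4.2 Witnesses

For $x\in U_j(\emptyset)$, let $N_j(x)$ be the set of elements reachable from $x$ along arcs $v\to w$ with $w\in X_j(v)$. It contains $x$. If $x\in U_j(F)$, then $N_j(x)\subseteq U_j(F)$.

We build a set $F\subseteq V_1$, starting from $F=\emptyset$. Process $j=2,\dots,k$ in increasing order. For each $j$, repeat the following step until $U_j(F)\cap V_1=\emptyset$ or the step has been performed $2k-2$ times.

> Choose $x\in U_j(F)\cap V_1$ with $|N_j(x)|$ minimum. Call $x$ a *$j$-witness* and add it to $F$.

The *trace* of a $j$-witness $x$ is $X_j(x)\cap V_1$. It contains $x$.

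**Lemma 6.**

1. *For each $j$, the traces of distinct $j$-witnesses are disjoint.*
2. *If $j<j'$ and $x'$ is a $j'$-witness, then $X_{j'}(x')$ contains no $j$-witness.*

*Proof.* Let $x$ be a $j$-witness, let $F_0$ be the set $F$ just before $x$ is added, and let $y$ lie in the trace of $x$. Then $y\in U_j(F_0)\cap V_1$ and $N_j(y)\subseteq N_j(x)$. By the choice of $x$, we have $N_j(y)=N_j(x)$. Thus $x\in N_j(y)$, and so $y\notin U_j(F_0\cup\{x\})$. The cell of every later $j$-witness lies in $U_j(F_0\cup\{x\})$ and therefore avoids $y$. This proves the first claim.

For the second claim, $X_{j'}(x')$ avoids all elements that were in $F$ when $x'$ was chosen. These include every $j$-witness. ∎

Let $F$ now be the final set, so $|F|\le2(k-1)^2$, and write $U_j=U_j(F)$. Call an index $j\ge2$ *attached* if there are $2k-2$ $j$-witnesses, and *detached* otherwise. By the stopping rule,
$$U_j\cap V_1=\emptyset\qquad\text{for every detached }j. \tag{6}$$

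The following proposition completes the proof of Theorem 2.

**Proposition 7.** *There is a nonempty set $J$ of detached indices with $\bigcup_{j\in J}U_j=\bigcup_{j\in J}V_j$.*

In the rest of this section we assume that Proposition 7 is false, and construct a $k$-partition of cost less than $\mathrm{OPT}$.

Some index is attached. Otherwise $J=\{2,\dots,k\}$ would satisfy the proposition, by Lemma 5 and (6). So we can define
$$\theta=\max\{I(B,V_1\setminus B): B\text{ is the trace of a }j\text{-witness for some attached }j\}.$$

### 4.3 Merging the detached parts

**Lemma 8.** *Let $j$ be detached, let $v\in U_j$, and put $X=X_j(v)$. If $a\ne j$ and $X\cap V_a\ne\emptyset$, then*
$$I(V_a\cap X,\,V_a\setminus X)\ge\theta-2\varepsilon .$$

*Proof.* By (6), $X$ avoids $V_1$, so $a\ne1$. Choose an attached index $h$ and an $h$-witness $x$ whose trace $B$ attains $\theta$. Then $h\ne j$. Put $H=X_h(x)\setminus X$. By (E3) and (E1), $H$ is $h$-admissible and $e(H)\le2\varepsilon$. Since $X$ avoids $V_1$, we have $H\cap V_1=B$.

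Modify $\mathcal P$ in three steps.

1. Split $V_a$ into $V_a\cap X$ and $V_a\setminus X$. The second set contains $S_a$. We obtain a $(k+1)$-partition in which each seed still lies inside one part.
2. Move $H$ into the part containing $S_h$. No part disappears, since $H$ avoids $V_a\cap X$ and all other seeds. By (E4), the cost rises by at most $2\varepsilon$.
3. Merge the part containing $H$ with the part $V_1\setminus B$. By (1), the cost drops by at least $I(B,V_1\setminus B)=\theta$.

The result is a $k$-partition of cost at most $\mathrm{OPT}+I(V_a\cap X,V_a\setminus X)+2\varepsilon-\theta$. Its cost is also at least $\mathrm{OPT}$. ∎

**Lemma 9.** *For some $1\le r\le k-1$, the indices $2,\dots,k$ can be partitioned into groups $J_1,\dots,J_r$, each containing an attached index, such that the sets $K_\ell=\bigcup_{j\in J_\ell}V_j$ satisfy*
$$f(V_1)+\sum_{\ell=1}^r f(K_\ell)\le\mathrm{OPT}-(k-1-r)(\theta-3\varepsilon). \tag{7}$$

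*Proof.* Start with $r=k-1$ singleton groups, for which (7) is an equality.

Suppose some group $J_\ell$ has only detached indices. By Lemma 5 and the failure of Proposition 7, there are $j\in J_\ell$ and $v\in U_j\setminus K_\ell$. The cell $X=X_j(v)$ avoids $V_1$, so it meets some number $q\ge1$ of the other sets $K_m$.

In the partition $\{V_1,K_1,\dots,K_r\}$, move $X$ into $K_\ell$. Every other part keeps its seeds, and by (E4) the cost rises by at most $\varepsilon$. Then merge the $q$ remainders $K_m\setminus X$, one at a time, into the part containing $X$. Each such $K_m$ contains a part $V_a$ that meets $X$. By (1) and Lemma 8, each merge therefore lowers the cost by at least $\theta-2\varepsilon$.

The net effect is to unite $J_\ell$ with $q$ other groups. The cost drops by at least $q(\theta-2\varepsilon)-\varepsilon\ge q(\theta-3\varepsilon)$, so (7) is preserved. The number of groups decreases, so repeating this step gives the required grouping. ∎

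### 4.4 Two cheap partitions

Choose an attached index $j_\ell\in J_\ell$ for each $\ell$, and number the groups so that $j_1<\dots<j_r$. Each attached index has $2k-2$ witnesses, so we can choose:

* two disjoint sets $M_1,M_1'$ of $j_1$-witnesses, each of size $k-r$;
* for each $\ell\ge2$, two disjoint one-element sets $M_\ell,M_\ell'$ of $j_\ell$-witnesses.

Let $M\subseteq V_1$ be the union of all these sets. Then $|M|=2(k-r)+2(r-1)=2k-2$. Put
$$H_\ell=\bigcup_{x\in M_\ell}X_{j_\ell}(x),\qquad H'_\ell=\bigcup_{x\in M'_\ell}X_{j_\ell}(x).$$
These sets are $j_\ell$-admissible. By (E2), $H_1$ and $H_1'$ have excess at most $(k-r)\varepsilon$. The others have excess at most $\varepsilon$.

**Lemma 10.** *There are disjoint sets $Y,Y'\subseteq V_1$ and $(r+1)$-partitions*
$$\mathcal Q=\{V_1\setminus Y,E_1,\dots,E_r\},\qquad\mathcal Q'=\{V_1\setminus Y',E'_1,\dots,E'_r\}$$
*such that $M_\ell\subseteq E_\ell\cap V_1\subseteq H_\ell$ and $M'_\ell\subseteq E'_\ell\cap V_1\subseteq H'_\ell$ for all $\ell$, and*
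$$\max\{f(\mathcal Q),f(\mathcal Q')\}<\mathrm{OPT}-(k-1-r)\theta+\Delta/2. \tag{8}$$

*Proof.* Define
$$A_\ell=H_\ell\setminus\bigcup_{m>\ell}(H_m\cup H'_m),\qquad A'_\ell=H'_\ell\setminus\bigcup_{m>\ell}(H_m\cup H'_m).$$
These sets are $j_\ell$-admissible. By Lemma 6(2), $M_\ell\subseteq A_\ell$ and $M'_\ell\subseteq A'_\ell$. Sets with different subscripts are disjoint by construction, and $A_\ell\cap A'_\ell\cap V_1=\emptyset$ by Lemma 6(1). Hence
$$Y=V_1\cap\bigcup_\ell A_\ell\qquad\text{and}\qquad Y'=V_1\cap\bigcup_\ell A'_\ell$$
are disjoint.

We next bound $\sum_\ell e(A_\ell)$. For $1\le\ell\le p\le r$, put
$$A_\ell^p=H_\ell\setminus\bigcup_{\ell<m\le p}(H_m\cup H'_m),\qquad s_p=\sum_{\ell\le p}e(A^p_\ell).$$
Then $s_1\le(k-r)\varepsilon$. Fix $p\ge2$, and for $0\le\ell<p$ let
$$L_\ell=(H_p\cup H'_p)\setminus(A_1^{p-1}\cup\dots\cup A_\ell^{p-1}).$$
Each $L_\ell$ is $j_p$-admissible, and $e(L_0)\le2\varepsilon$ by (E2). The sets $A_\ell^{p-1}$ are pairwise disjoint, so $A_\ell^{p-1}\setminus L_{\ell-1}=A_\ell^p$. Thus (E3) gives
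$$e(A_\ell^p)+e(L_\ell)\le e(A_\ell^{p-1})+e(L_{\ell-1})\qquad(1\le\ell<p).$$
Sum over $\ell$, and use $e(L_{p-1})\ge0$ and $e(A_p^p)=e(H_p)\le\varepsilon$. This gives $s_p\le s_{p-1}+3\varepsilon$. Therefore
$$\sum_{\ell=1}^r e(A_\ell)=s_r\le(k+2r-3)\varepsilon .$$

Start from $\{V_1,K_1,\dots,K_r\}$. For $\ell=1,\dots,r$, move $A_\ell$ into the part containing $S_{j_\ell}$. No seed element changes its part, so no part disappears. Call the resulting partition $\mathcal Q$, and let $E_\ell$ be its part containing $S_{j_\ell}$. Then $E_\ell\cap V_1=A_\ell\cap V_1$, and the remaining part is $V_1\setminus Y$. By (E4) and (7),
$$f(\mathcal Q)\le\mathrm{OPT}-(k-1-r)\theta+\bigl(3(k-1-r)+k+2r-3\bigr)\varepsilon .$$
The last term equals $(4k-r-6)\varepsilon$, which is less than $4k\varepsilon=\Delta/2$. The same construction with the sets $A'_\ell$ gives $\mathcal Q'$. ∎

### 4.5 Gaining the gap

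Choose $C$ with $M\subseteq C\subseteq V_1$ and $g(C)=\kappa_1(M)$. Since $|M|=2k-2$, the definition of $\Delta=\Delta_1$ gives
$$g(C)\le g(V_1)-\Delta. \tag{9}$$
Define
$$\mathcal R=\{E_1\cap C,\dots,E_r\cap C,\ V\setminus(C\cap Y)\},$$
$$\mathcal R'=\{E'_1\cap C,\dots,E'_r\cap C,\ V\setminus(C\cap Y')\}.$$
The sets $E_\ell\cap C$ partition $C\cap Y$, and each contains $M_\ell$. The last set of $\mathcal R$ contains $V\setminus V_1$. So $\mathcal R$ is an $(r+1)$-partition, and likewise so is $\mathcal R'$.

**Lemma 11.** $f(\mathcal R)+f(\mathcal R')\le f(\mathcal Q)+f(\mathcal Q')-\Delta$.

*Proof.* Put
$$D=V_1\setminus(Y\setminus C),\qquad D'=V_1\setminus(Y'\setminus C),\qquad G_\ell=(C\setminus Y')\cup E_1\cup\dots\cup E_\ell .$$
Thus $G_0=C\setminus Y'$ and $G_r=(C\setminus Y')\cup Y\cup(V\setminus V_1)$. Each of the following is one application of submodularity, with the intersection written first on the right:
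$$\begin{aligned}
f(C)+f(V_1\setminus Y')&\ge f(G_0)+f(D'),\\
f(E_\ell)+f(G_{\ell-1})&\ge f(E_\ell\cap C)+f(G_\ell)\qquad(1\le\ell\le r),\\
f(G_r)+f(V\setminus C)&\ge f(V\setminus D)+f\bigl(V\setminus(C\cap Y')\bigr).
\end{aligned}$$
The second line uses $E_\ell\cap V_1\subseteq Y$ and $Y\cap Y'=\emptyset$. The third also uses $Y\cap Y'=\emptyset$. Adding the inequalities cancels every $f(G_\ell)$:
$$f(V_1\setminus Y')+\sum_\ell f(E_\ell)+f(C)+f(V\setminus C)\ \ge\ \sum_\ell f(E_\ell\cap C)+f\bigl(V\setminus(C\cap Y')\bigr)+f(D')+f(V\setminus D).$$
Add the same inequality with primed and unprimed sets exchanged, and subtract $2f(V)$ from both sides. This gives
$$f(\mathcal Q)+f(\mathcal Q')+2g(C)\ge f(\mathcal R)+f(\mathcal R')+g(D)+g(D'). \tag{10}$$

Since $Y\cap Y'=\emptyset$, we have $D\cup D'=V_1$. Also $M\subseteq C\subseteq D\cap D'\subseteq V_1$, so $g(D\cap D')\ge\kappa_1(M)=g(C)$. By submodularity of $g$ and (9),
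$$g(D)+g(D')\ge g(V_1)+g(C)\ge2g(C)+\Delta .$$
Substituting this into (10) proves the lemma. ∎

By Lemma 11 and (8), one of $\mathcal R,\mathcal R'$ costs less than $\mathrm{OPT}-(k-1-r)\theta$. By symmetry, assume it is $\mathcal R$.

Its part $Z=E_1\cap C$ satisfies $M_1\subseteq Z\subseteq H_1\cap V_1$. By Lemma 6(1), the traces of the $k-r$ witnesses in $M_1$ therefore divide $Z$ into $k-r$ nonempty pieces. Split off $k-r-1$ of these pieces, one at a time. Each split separates a subset of a trace $B$ from a subset of $V_1\setminus B$. By (1), it raises the cost by at most $I(B,V_1\setminus B)\le\theta$.

The resulting partition has $(r+1)+(k-r-1)=k$ parts and costs less than $\mathrm{OPT}$. This contradiction proves Proposition 7, and with it Theorems 2 and 1. ∎

## 5. Counting minimum partitions

We prove Theorem 3. We uncross two partitions along a connected split of their intersection graph, an operation used for small $k$ in [10, 15]. We also use $st$-numberings [14]: the vertices of a 2-connected graph can be ordered so that every vertex but the first has an earlier neighbour, and every vertex but the last has a later neighbour.

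**Lemma 12.** *Let $f$ be strictly submodular. Let $\{P_1,\dots,P_k\}$ and $\{Q_1,\dots,Q_k\}$ be minimum $k$-partitions with $P_i\cap Q_i\ne\emptyset$ and $|P_i|=|Q_i|$ for all $i$. Then $P_i=Q_i$ for all $i$.*

*Proof.* Let $\Gamma$ be the bipartite graph on $2k$ vertices $p_i,q_i$ in which $p_iq_j$ is an edge when $P_i\cap Q_j\ne\emptyset$. Each component is a union of pairs $\{p_i,q_i\}$. A component with $m$ pairs gives two minimum $m$-partitions of the same subset of $V$. If the two $k$-partitions differ, some component has $m\ge2$. Restricting to it, we may assume that $\Gamma$ is connected and $k\ge2$, and derive a contradiction.

We claim that $\Gamma$ has no cut vertex. By symmetry, suppose $p_i$ is one. Take a component of $\Gamma-p_i$ that does not contain $q_i$. It consists of the pairs $\{p_j,q_j\}$ for $j$ in some nonempty set $J$, and it contains all neighbours of these $p_j$. So $\bigcup_{j\in J}P_j\subseteq\bigcup_{j\in J}Q_j$. The two unions have the same size, so they are equal. Then $p_i$ has no neighbour in the component, contradicting the connectivity of $\Gamma$.

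Take an $st$-numbering of $\Gamma$. Let $A_1,\dots,A_k$ be the sets corresponding to the first $k$ vertices, in order. Let $B_1,\dots,B_k$ correspond to the last $k$ vertices, in reverse order. For $i\ge2$, the set $L_i=A_i\cap(A_1\cup\dots\cup A_{i-1})$ is nonempty. Repeated submodularity gives
$$\sum_{i=1}^k f(A_i)>f\Bigl(\bigcup_i A_i\Bigr)+\sum_{i=2}^k f(L_i).$$
The inequality is strict because $A_1$ and $A_2$ are incomparable: otherwise one of them would correspond to a vertex of degree one. The same inequality holds for the $B_i$, with $L_i'=B_i\cap(B_1\cup\dots\cup B_{i-1})$.

Every element of $V$ lies in exactly two of the $2k$ sets. Hence $L_2,\dots,L_k$ partition the set of elements lying in two of the $A_i$, which is $V\setminus\bigcup_iB_i$. So $\{L_2,\dots,L_k,\bigcup_iB_i\}$ is a $k$-partition, and likewise so is $\{L'_2,\dots,L'_k,\bigcup_iA_i\}$. Their total cost is less than twice the optimum, a contradiction. ∎

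*Proof of Theorem 3.* Order $V$ linearly, and list the parts of each partition in the order of their least elements. There are at most $\binom{n-1}{k-1}$ possibilities for these least elements and $\binom{n-1}{k-1}$ possibilities for the sequence of part sizes. By Lemma 12, these data determine a minimum $k$-partition. This proves the bound.

For listing, note that Section 4 started from an arbitrary minimum $k$-partition $\mathcal P$. If $\Delta>0$, then $\mathcal C$ contains a nonempty proper union of parts of $\mathcal P$ itself. If $\Delta=0$, then $V_1$ is a minimizer in one of the problems defining the sets of type (a).

Since $g$ is strictly submodular, the minimizers of each such problem form a chain. So each of them is, for some $v$, the smallest minimizer over $\{X:S\cup\{v\}\subseteq X\subseteq V\setminus T\}$. Add all these smallest minimizers to $\mathcal C$. Now $\mathcal C$ contains a nonempty proper union of parts of *every* minimum $k$-partition.

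Run the recursion of Section 3, keeping all distinct cheapest partitions at each call. Each call returns at most $n^{2k}$ partitions, so the time remains $n^{O(k^3)}$. ∎

## 6. The exponent must grow with $k$

**Proposition 13.** *For $n>k\ge2$, every deterministic algorithm for minimum $k$-partition makes at least $\binom n{k-1}-1$ oracle calls in the worst case.*

*Proof.* Let $f_0(X)=|X|(n-|X|)$. Its minimum $k$-partitions consist of $k-1$ singletons and one larger part. For incomparable $X,Y$, its submodular inequality has slack $2|X\setminus Y|\,|Y\setminus X|\ge2$.

For each $T$ with $|T|=k-1$, lowering the value at $V\setminus T$ by one therefore gives a submodular function $f_T$. Its unique minimum $k$-partition consists of $V\setminus T$ and the singletons of $T$. Answer all queries according to $f_0$. While two of the sets $V\setminus T$ remain unqueried, two functions with different unique optima are consistent with the answers. ∎

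The best possible exponent thus lies between $k-1$ and $O(k^3)$. We leave open whether $n^{O(k)}$ time is achievable, as it is for graph and hypergraph $k$-cut.

## References

1. K. Chandrasekaran, C. Chekuri. Hypergraph $k$-cut for fixed $k$ in deterministic polynomial time. FOCS 2020; arXiv:2009.12442.
2. K. Chandrasekaran, C. Chekuri. Min–max partitioning of hypergraphs and symmetric submodular functions. *Combinatorica* 43 (2023).
3. K. Chandrasekaran, C. Xu, X. Yu. Hypergraph $k$-cut in randomized polynomial time. *Math. Program.* 186 (2021).
4. C. Chekuri, A. Ene. Approximation algorithms for submodular multiway partition. FOCS 2011; arXiv:1105.2048.
5. Y. Cong, C. Xu. Sharp bounds on the number of small cuts. arXiv:2609.10255 (2026).
6. E. Dahlhaus, D. S. Johnson, C. H. Papadimitriou, P. D. Seymour, M. Yannakakis. The complexity of multiterminal cuts. *SIAM J. Comput.* 23 (1994).
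7. O. Goldschmidt, D. S. Hochbaum. A polynomial algorithm for the $k$-cut problem for fixed $k$. *Math. Oper. Res.* 19 (1994).
8. A. Gupta, D. G. Harris, E. Lee, J. Li. Optimal bounds for the $k$-cut problem. *J. ACM* 69 (2022).
9. S. Hidaka. Polynomial algorithm for $k$-partition minimization of monotone submodular function. arXiv:1802.01914 (2018).
10. T. Hirayama, Y. Liu, K. Makino, K. Shi, C. Xu. A polynomial time algorithm for finding a minimum 4-partition of a submodular function. *Math. Program.* 207 (2024).
11. S. Iwata, L. Fleischer, S. Fujishige. A combinatorial strongly polynomial algorithm for minimizing submodular functions. *J. ACM* 48 (2001).
12. Y. Kamidoi, N. Yoshida, H. Nagamochi. A deterministic algorithm for finding all minimum $k$-way cuts. *SIAM J. Comput.* 36 (2007).
13. D. R. Karger, C. Stein. A new approach to the minimum cut problem. *J. ACM* 43 (1996).
14. A. Lempel, S. Even, I. Cederbaum. An algorithm for planarity testing of graphs. In *Theory of Graphs (Rome, 1966)*, Gordon and Breach, 1967.
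15. Y. Liu, K. Shi, C. Xu. A polynomial time algorithm for finding a minimum 5-partition of a submodular function. arXiv:2611.21187 (2026).
16. K. Okumoto, T. Fukunaga, H. Nagamochi. Divide-and-conquer algorithms for partitioning hypergraphs and submodular systems. *Algorithmica* 62 (2012).
17. M. Queyranne. Minimizing symmetric submodular functions. *Math. Program.* 82 (1998).
18. R. Santiago. New approximations and hardness results for submodular partitioning problems. arXiv:2006.14312 (2020).
19. A. Schrijver. A combinatorial algorithm minimizing submodular functions in strongly polynomial time. *J. Combin. Theory Ser. B* 80 (2000).
20. M. Thorup. Minimum $k$-way cuts via deterministic greedy tree packing. STOC 2008.
21. L. Zhao, H. Nagamochi, T. Ibaraki. Greedy splitting algorithms for approximating multiway partition problems. *Math. Program.* 102 (2005).
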